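# Physical Measures for Non-Integrable Partially Hyperbolic Attractors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study $C^\infty$ partially hyperbolic attractors with one-dimensional center, in any dimension. We prove that an ergodic u-Gibbs state with zero center exponent is a physical measure, unless the stable and unstable foliations are jointly integrable to infinite order along it. It follows that an attractor with no such exceptional state has finitely many physical measures, whose basins cover almost all of its basin of attraction. We assume no genericity, no dynamical coherence, no bound on the center derivative beyond domination, and no regularity of the stable foliation.

## 1. Introduction

Palis [Pa] conjectured that a typical dynamical system has finitely many physical measures, whose basins cover almost every point. For partially hyperbolic attractors the candidates are the u-Gibbs states. Bonatti–Viana [BV] and Alves–Bonatti–Viana [ABV] treated mostly contracting and mostly expanding centers. When the center is one-dimensional, Palis' conclusion holds as soon as no ergodic u-Gibbs state has zero center exponent [HYY, CM]. With a zero exponent it can fail, even for transitive $C^\infty$ diffeomorphisms [CYZ].

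Positive results that allow a zero exponent require extra structure. Tsujii [Ts] treated generic partially hyperbolic surface endomorphisms. Bortolotti [Bo] treated dynamically coherent attractors in dimension three with a nearly isometric center, a Lipschitz stable foliation, and transversal stable projections of unstable leaves. He pointed out the need to weaken the last two assumptions. Viana–Yang [VY] treated perturbations of circle skew products with an absolutely continuous center-stable foliation. Tsujii–Zhang [TZ2] recently treated a neighborhood of the time-one map of a generic volume-preserving Anosov flow in dimension three.

For positive center exponent there is a general dichotomy. By Katz [Ka] and Eskin–Potrie–Zhang [EPZ], such a u-Gibbs state in dimension three is physical, or its support is jointly integrable up to every order; see also [BEFR]. These proofs use exponential growth along the center. We obtain the dichotomy for zero exponent, in every dimension. This is the case that decides Palis' conclusion.

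**Theorem.** *Let $\Lambda$ be a partially hyperbolic attractor with one-dimensional center of a $C^\infty$ diffeomorphism. At least one of the following holds.*

1. *There are finitely many physical measures on $\Lambda$, and their basins cover Lebesgue almost every point of the basin of attraction.*
2. *$\Lambda$ carries an ergodic u-Gibbs state with zero center exponent along which the stable and unstable foliations are jointly integrable to infinite order.*

In particular, for $C^\infty$ maps, the conclusion of [Bo, Theorem A] follows from its transversality hypothesis alone, and any finite order of contact can replace transversality. Our proof uses many derivatives, so it does not contain the $C^2$ statement of [Bo]. We also do not prove that the second alternative forces true joint integrability.

### 1.1. Strategy of the proof

The main inequality says that a translation of size $r$ along the center barely changes the stable projection of a u-Gibbs state, when it is viewed at the finer resolution $r^{1+\eta}$. By iterating it, we show that every disc close to a typical unstable leaf meets the basin.

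Stable holonomies are only Hölder, but stable *leaves* are smooth. The center distance between two nearby unstable leaves is therefore, up to a tiny error, a smooth function of a finite jet of the stable leaf. Normal forms place these functions in a finite-dimensional space, which prevents them from degenerating at most scales. This idea comes from the templates of [TZ1, EPZ]. Cancellation then comes from an argument of Dolgopyat type [D], organized on a tree as in [DJ]. We count the leaves on which cancellation fails, in the manner of Erdős and Kahane [PSS].

### 1.2. Structure of the work

Section 2 contains the definitions and statements, and Section 3 the geometric tools. Section 4 proves the main inequality, and Section 5 deduces the theorems. Section 6 discusses the hypothesis.

## 2. Definitions and Statements

### 2.1. Prerequisites

Let $f$ be a $C^\infty$ diffeomorphism of a compact manifold $M$. An **attractor** is a set $\Lambda=\bigcap_{n\ge0}f^n(\mathcal N)$, where $\mathcal N$ is open and $f(\overline{\mathcal N})\subset\mathcal N$. Its basin is $B(\Lambda)=\bigcup_n f^{-n}\mathcal N$. We assume that $T_\Lambda M=E^s\oplus E^c\oplus E^u$ is an invariant splitting into nonzero bundles, that $\dim E^c=1$, and that for some metric and all unit vectors $v^*\in E^*_x$,
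$$|Dfv^s|<\min(1,|Dfv^c|),\qquad \max(1,|Dfv^c|)<|Dfv^u|.$$
We write $W^s,W^u$ for the strong leaves, and $B^u(x,\tau)$ for a ball in $W^u(x)$.

The **basin** $B(\mu)$ of an invariant probability $\mu$ is the set of points $z$ whose empirical measures $\frac1n\sum_{i<n}\delta_{f^iz}$ converge to $\mu$. The measure is **physical** if $B(\mu)$ has positive volume. It is a **u-Gibbs state** if it lives on $\Lambda$ and has absolutely continuous conditional measures on unstable leaves. Its center exponent is $\lambda^c(\mu)=\int\log\|Df|_{E^c}\|\,d\mu$.

**Proposition 2.1.**

1. *The u-Gibbs states form a compact set, and their ergodic components are u-Gibbs states. For Lebesgue almost every $z\in B(\Lambda)$, every limit of the empirical measures is a u-Gibbs state* [BDV, §11.2].
2. *For almost every $z\in B(\Lambda)$, these limits all have the same center exponent $\lambda^c(z)$* [CYZ, Theorem A].
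3. *For every $c>0$, almost every point with $\lambda^c(z)\ge c$ lies in the basin of one of finitely many ergodic physical measures* [ABV, Theorem A].

### 2.2. The contact condition

For $x,y\in\Lambda$ close to each other on a stable leaf, put
$$\operatorname{gap}_{x,y}(\tau)=\sup\{\operatorname{dist}(W^s_{loc}(x'),W^u_{loc}(y)) : x'\in B^u(x,\tau)\}.$$
This vanishes for small $\tau$ exactly when the stable holonomy sends a neighborhood of $x$ in $W^u(x)$ into $W^u(y)$.

**Definition 2.2.** The leaves $W^u(x)$ and $W^u(y)$ have **contact of infinite order** at $x$ if $\operatorname{gap}_{x,y}(\tau)=O(\tau^K)$ for every $K$.

**Definition 2.3.** An invariant measure $\mu$ is **flat**, or jointly integrable to infinite order, if this happens for $\mu$-almost every $x$ and almost every $y$ with respect to the conditional measure of $\mu$ on $W^s_{loc}(x)$.

### 2.3. Main results

**Theorem A.** *Suppose that no ergodic u-Gibbs state with zero center exponent is flat. Then $\Lambda$ supports finitely many physical measures. They are ergodic u-Gibbs states, and their basins cover Lebesgue almost every point of $B(\Lambda)$.*

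The next two results need no hypothesis on the attractor beyond those of §2.1.

**Theorem B.** *Let $\mu$ be an ergodic u-Gibbs state with $\lambda^c(\mu)=0$ that is not flat. Then $\mu$ is physical. Moreover, there is an open set $\mathcal O$ with $\mu(\mathcal O)>0$ such that:*

- *Lebesgue almost every point whose orbit visits $\mathcal O$ infinitely often belongs to $B(\mu)$;*
- *every other ergodic u-Gibbs state gives $\mathcal O$ measure zero.*

**Corollary C.** *For Lebesgue almost every $z\in B(\Lambda)$, either $z$ lies in the basin of an ergodic physical measure, or every limit of its empirical measures is an average of flat ergodic u-Gibbs states with zero center exponent.*

## 3. Toolbox

Until the end of §5.1, $\mu$ is a measure as in Theorem B.

### 3.1. Conventions

Fix $\lambda>0$ and $\bar\lambda>1$ such that the inequalities of §2.1 hold with a factor $e^{2\lambda}$ to spare, and $\|Df^{\pm1}\|\le e^{\bar\lambda}$. Fix $\theta\in(0,1/10)$ such that the bundles and the local leaves are $4\theta$-Hölder. We write $x+v$ for $\exp_xv$. The unit vector $e(x)$ spans $E^c_x$, and is chosen continuously on each small set considered.

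Take a finite partition of small diameter whose boundary has $\tau$-neighborhoods of measure $O(\tau)$. Cut it by local unstable leaves, and refine it by all its forward images. This gives a measurable partition $\xi^u$ such that $\xi^u_j=f^{-j}\xi^u$ becomes finer as $j$ increases, and
$$\mu\{x: B^u(x,\tau)\not\subset\xi^u(x)\}=O(\tau).\tag{3.1}$$
The same construction for $f^{-1}$ gives $\xi^s$ and $\xi^s_j=f^j\xi^s$. The unstable conditional measures of $\mu$ have densities given by the usual product of Jacobians. Their logarithms are uniformly Hölder, also across leaves.

Throughout, $k$ is a large integer and
$$r=e^{-k},\qquad T=Lk,$$
where the integer $L$ is fixed so that $e^{-\lambda\theta T}\le r^{20}$. The letters $C,c$ denote positive constants independent of $k$.

A property depending on $k$ holds **eventually** if, for every $C$ and $\mu$-almost every $x$, it holds at $f^nx$ for all $|n|\le Ck$ once $k$ is large. By the ergodic theorem, the Birkhoff sums of an integrable function over all time intervals contained in $[-Ck,Ck]$ eventually equal their means up to any fixed multiple of $k$. By the Borel–Cantelli lemma, a property that fails on a set of measure $O(r^c)$ holds eventually.

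A small number $\beta>0$ will be chosen last. Put
$$\nu(x)=\frac1{\beta k}\max_{0\le i\le3T}\big|\log\|Df^i|_{E^c_x}\|\big|,$$
and call $x$ **neutral** if $\nu(x)\le10$.

### 3.2. Gaps and shadows

In the exponential chart at $x\in\Lambda$, let $\Sigma$ be a $C^1$ graph over $E^u_x$ with small slope, passing near $x$. Let $\Gamma_x(\Sigma)\in E^c_x$ be the unique vector such that $W^s_{loc}(x)+\Gamma_x(\Sigma)$ meets $\Sigma$. Its length is comparable to $\operatorname{dist}(W^s_{loc}(x),\Sigma)$.

Let $z\in W^s_{loc}(x)$ and $y\in\Sigma$ be the points with $y-z=\Gamma_x(\Sigma)$. Let $\epsilon$ bound the slope of $\Sigma$ and the distance of these points to $x$. Then $fy-fz=Df\,\Gamma_x(\Sigma)+O(\epsilon|\Gamma_x(\Sigma)|)$. By transversality,
$$\Gamma_{fx}(f\Sigma)=Df\,\Gamma_x(\Sigma)+O(\epsilon|\Gamma_x(\Sigma)|),\tag{3.2}$$
and the two points defining $\Gamma_{fx}(f\Sigma)$ lie within $O(\epsilon|\Gamma_x(\Sigma)|)$ of $fz$ and $fy$.

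**Lemma 3.1 (shadowing).** *Fix $c>0$, let $r\le\varepsilon\le r^c$, and let $\beta$ be small in terms of $c$. Let $\Sigma_0$ be a piece of an unstable leaf. Suppose that near each $x\in\Sigma_0$ the disc $\Sigma$ is a graph over the $\varepsilon^{1/2}$-ball of $E^u_x$, has slope at most $\varepsilon^\theta$, and passes within $\varepsilon$ of $x$. Then there is an injective map $h$ from the neutral points of $\Sigma_0$ to $\Sigma$ with the following properties.*

1. *For $0\le i\le3T$, we have $\operatorname{dist}(f^ix,f^ihx)\le\varepsilon^{1-\theta/4}$, and $f^ihf^{-i}$ has Jacobian $1+O(\varepsilon^{\theta/2})$.*
2. *For $T\le n\le2T$,*
$$f^nhx=f^nx+Df^n\Gamma_x(\Sigma)+O(\varepsilon^{\theta/2}|\Gamma_x(\Sigma)|+r^{10}).$$
*Near this point, $f^n\Sigma$ is a graph of slope $O(\varepsilon^{1/2})$ over the $\varepsilon^{1/2}$-ball of $E^u_{f^nx}$.*

*Proof.* Let $x_i=f^ix$, and let $\Sigma_i$ be the piece of $f^i\Sigma$ over the $\varepsilon^{1/2}$-ball at $x_i$. Let $z_i,y_i$ be the points defining $t_i=\Gamma_{x_i}(\Sigma_i)$. We claim that they lie within $\frac12\varepsilon^{1-\theta/4}$ of $x_i$.

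While this holds, $\Sigma_{i+1}$ is again a graph. Its slope is at most $e^{-\lambda}$ times the previous slope, plus $O(\varepsilon^{1/2})$. So (3.2) and neutrality give
$$t_i=(1+O(k\varepsilon^\theta))Df^it_0,\qquad \operatorname{dist}(x_i,z_i)=O(\varepsilon e^{-\lambda i}+\varepsilon^\theta e^{10\beta k}|t_0|).$$
This proves the claim by induction.

Define $f^{3T}hx$ to be the point of $\Sigma_{3T}$ on the disc normal to $W^u(x_{3T})$ at $x_{3T}$. Backward contraction along the $\Sigma_i$ gives
$$\operatorname{dist}(f^ihx,y_i)=O\big(e^{10\beta k}(\varepsilon e^{-\lambda(3T-i)}+\varepsilon^\theta|t_0|)\big),$$
and the distance estimates follow. Nearby normal discs are disjoint, so $h$ is injective. The normal projection has Jacobian $1+O(\varepsilon^{1/2})$. At each of the $O(k)$ steps, the Jacobians of $f$ along the two discs have ratio $1+O(\varepsilon^\theta)$. ∎

**Lemma 3.2 (additivity).** *Let $\Sigma,\Sigma'$ be unstable leaves passing within $\varepsilon$ of $x$, let $\nu(x)\le9$, and let $y=hx\in\Sigma$. Identifying $E^c$ with $\mathbb R$ through $e$,*
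$$\Gamma_y(\Sigma')=\Gamma_x(\Sigma')-\Gamma_x(\Sigma)+O\big(\varepsilon^{\theta/3}(|\Gamma_x(\Sigma)|+|\Gamma_x(\Sigma')|)+r^9\big).$$

*Proof.* The center derivatives along the orbits of $x$ and $y$ have ratio $1+O(k\varepsilon^\theta)$, so $y$ is neutral. The shadows of $x$ and $y$ on $\Sigma'$ stay close up to time $3T$, so they are $r^{10}$-close at time $T$. Compare the three formulas given by Lemma 3.1(2) at time $T$. ∎

### 3.3. Finite-dimensional spaces

We treat two cases together. Either $(g,\xi)=(f,\xi^u)$ and $\jmath(x)$ is the $N$-jet of $W^s(x)$ at $x$, or $(g,\xi)=(f^{-1},\xi^s)$ and $\jmath(x)$ is the $N$-jet of $W^u(x)$ at $x$.

The space of jets embeds in an iterated Grassmann bundle $\hat M$. This is a compact manifold, on which $g$ induces a smooth diffeomorphism $\hat g$. The section $\jmath$ is equivariant. It is Hölder, by interpolation, because local leaves vary Hölder continuously and have bounded derivatives of every order.

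For a function $v$, let $|v|_j$ denote its essential oscillation on $\xi_j(x)$, for the conditional measure.

**Lemma 3.3.** *Given $N$ and $K'$, there are $N'$, $\vartheta>0$, and a measurable family of finite-dimensional spaces $V(x)$ of continuous functions on the leaf containing $\xi(x)$. They satisfy $V(gx)\circ g=V(x)$, and the following hold almost everywhere.*

1. *For $\Phi\in C^{N'}(\hat M)$ and $j\ge0$, the function $\Phi\circ\jmath$ is within $C(x)e^{-K'j}\|\Phi\|_{C^{N'}}$ of an element of $V(x)$ on $\xi_j(x)$. Here $\log C(g^nx)=o(|n|)$.*
2. *There is an integrable $p\ge0$ such that $|v|_j\le e^{p(g^jx)}|v|_{j+1}$ for $v\in V(x)$.*
3. *There is a finite measurable function $R$ such that every $v\in V(x)$ has variance at least $|v|_j^2/R(g^jx)^2$ on $\xi_j(x)$. Its oscillation on almost every atom of $\xi_{j+i}$ inside $\xi_j(x)$ is at most $R(g^jx)e^{-\vartheta i}|v|_j$.*

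*Proof.* Since $\jmath$ is Hölder, the sets $\hat g^{-n}\jmath(\xi_j(x))$ have diameter $O(e^{-\vartheta(n+j)})$ for some $\vartheta>0$. So $\jmath$ maps the leaf into the Pesin unstable manifold $\hat W_x$ of $\jmath(x)$ for the measure $\jmath_*\mu$. For large $j$, it maps $\xi_j(x)$ into the local unstable manifold.

We use the normal form theorem of Kalinin–Sadovskaya [KS, Theorem 2.5]. It gives measurable charts $H_x:\hat W_x\to T_{\jmath(x)}\hat W_x$, centered at $\jmath(x)$ and of any prescribed finite smoothness. All the maps $H_{g^nx}\hat g^nH_x^{-1}$, $n\in\mathbb Z$, are polynomials of bounded degree.

Let $\hat V(x)$ be spanned by the functions $P\circ H_{g^nx}\circ\hat g^n$, where $n\in\mathbb Z$ and $P$ is a polynomial of degree less than $N'$. This family is equivariant. It consists of polynomials of bounded degree in $H_x$. Put $V(x)=\hat V(x)\circ\jmath$.

Taylor's formula gives the bound in (1) when $\vartheta N'\ge K'$. The best constant $C(x)\ge1$ satisfies $C(gx)\le\mathrm{const}\cdot C(x)$, as one sees by replacing $\Phi$ with $\Phi\circ\hat g$. Thus $\log C\circ g-\log C$ is a coboundary that is bounded above. It is therefore integrable with zero mean, which proves (1).

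The dimension of $\hat V(x)$ modulo the kernel of $|\cdot|_0$ does not increase along orbits, so it is constant almost everywhere. Hence all the seminorms $|\cdot|_j$ have the same kernel. Statement (3) follows from the equivalence of norms on the quotient, because functions in $\hat V(x)$ are smooth.

Let $p_0(x)\ge0$ be the logarithm of the ratio between the volumes of the unit balls of $|\cdot|_1$ and $|\cdot|_0$ in the quotient. By convexity, $|v|_0\le Ce^{p_0(x)}|v|_1$. It remains to show that $p_0$ is integrable.

Choose a set of positive measure on which the jets of $H_x^{\pm1}$ are bounded, and on which $|\cdot|_0$ is uniformly comparable to the quotient of the coefficient norm. Derivatives of $\hat g^n$ of bounded order grow at most exponentially. So $|v|_0\le e^{Cn}|v|_n$ whenever $x$ and $g^nx$ belong to this set. Then $\sum_{j<n}p_0(g^jx)\le Cn$ at these times, and the ergodic theorem gives $\int p_0\,d\mu<\infty$. ∎

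### 3.4. Contact at all scales

**Lemma 3.4.** *There are $K$ and a set $\Omega$ of positive measure with the following property. For $x\in\Omega$, the set of $y\in\xi^s(x)$ such that $\operatorname{gap}_{x,y}(\tau)\ge\tau^K$ for all $\tau\le1/K$ has positive conditional measure.*

*Proof.* Take a typical $x$, and $y\in\xi^s(x)$ for which the contact is not of infinite order. It suffices to find some $K$ for this pair. Put
$$o_j=\sup_{x'\in\xi^u_j(x)}|\Gamma_{x'}(W^u_{loc}(y))|\le1.$$
For large $j$, the atom $\xi^u_j(x)$ lies between the balls of radii $e^{-2\bar\lambda j}$ and $e^{-\lambda j}$. So there is $K_0$ such that $o_{2j}\ge e^{-K_0j}$ for infinitely many $j$.

Iterate $\lfloor j/2\rfloor$ times. By (3.2) and $\lambda^c(\mu)=0$, the gaps on $\xi^u_j(x)$ change by a factor $e^{o(j)}$. The whole configuration now has size $O(e^{-\lambda j/2})$. Measure the gaps in one fixed chart, and replace the stable leaves by their Taylor polynomials of high order. The gap becomes a smooth function of the stable jet. Lemma 3.3, with $N$ and $K'$ large in terms of $K_0$, then gives $v\in V(x)$ such that
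$$o_i=e^{o(j)}|v|_i+O(e^{-20K_0j})\qquad(j\le i\le4j).$$
Here we used that the gap vanishes at $x$.

By Lemma 3.3(2), the Oseledets theorem applies to $V$ modulo the kernel. So there are a basis $(v_l)$ and exponents $\chi_l$ with
$$\Big|\sum_l a_lv_l\Big|_i=e^{o(i)}\max_l|a_l|e^{-\chi_li},$$
uniformly in the coefficients. Choose $K_1\in(K_0,2K_0)$ different from every $\chi_l$.

Suppose that $j$ is large, $o_{2j}\ge e^{-K_1j}o_j$ and $o_{2j}\ge e^{-2K_1j}$. The term that dominates at level $2j$ must have $\chi_l<K_1$, since otherwise the first inequality would fail. That term gives $o_{4j}\ge e^{-2K_1j}o_{2j}$. So both inequalities hold with $2j$ in place of $j$. They hold for some arbitrarily large $j$, and induction gives $o_i\ge e^{-2K_1i}$ for all large $i$. ∎

## 4. The Main Inequality

Put $\tau=r^{1-\theta/2}$, and let $\operatorname{Av}_x$ denote the volume average over $y\in B^u(x,\tau)$. By (3.1) and the regularity of the densities, if $W$ is a union of atoms of $\xi^u$ and $|\psi|\le1$, then
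$$\int_W\operatorname{Av}_x\psi\,d\mu(x)=\int_W\psi\,d\mu+O(r^c).\tag{4.1}$$

**Proposition 4.1 (Main Inequality).** *For suitable small $\eta,\beta>0$, there are sets $\mathcal E_k$, each a union of atoms of $\xi^u_{5T}$, with the following properties. Eventually $x\notin\mathcal E_k$, and $\nu\le2$ outside $\mathcal E_k$. If $W$ is a union of atoms of $\xi^u$, and $\varphi:M\to[0,1]$ has Lipschitz constant at most $r^{-1-3\eta/4}$, then*
$$\int_W\sup_{|t|\le kr}\Big|\operatorname{Av}_x\big[\varphi(f^{2T}y+t\,Df^{2T}e(y))-\varphi(f^{2T}y)\big]\Big|\,d\mu(x)\le r^c+C\mu(W\cap\mathcal E_k).$$

### 4.1. A smoothing lemma

This subsection involves no dynamics. Let $(A,\alpha)$ and $(U,m)$ be probability spaces, and let $\gamma:A\times U\to[-1,1]$ be measurable. One should think of $\gamma(a,\cdot)$ as the stable projection of an unstable plaque $a$.

Let $\mathcal U_0=\{U\},\mathcal U_1,\dots,\mathcal U_J$ be successively finer countable partitions, with $J\le2Lk$. For $j>J$, let $\mathcal U_j$ be the partition into points. Given $u\in U$, write $|v|_j$ for the oscillation of $v$ on $\mathcal U_j(u)$.

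Fix constants $D,R,\kappa,\vartheta$. We call $u$ **regular** if there is a space $V$ of bounded functions on $U$, of dimension at most $D$, satisfying the following.

**(R1)** Each $\gamma(a,\cdot)$ is uniformly within $r^2$ of some $v_a\in V$, and $|\gamma(a,\cdot)|_J\le r^2$.

**(R2)** There are $p_j\ge0$ with $|v|_j\le e^{p_j}|v|_{j+1}$ for $v\in V$ and $j<J$. There is a set $S_0$ of levels with $\sum_{j\in S_0}(1+p_j)\le\kappa k/(20D)$, such that for $j<J$ outside $S_0$:

- $p_j\le R$;
- each $v\in V$ has variance at least $|v|_j^2/R^2$ on $\mathcal U_j(u)$;
- each $v\in V$ has oscillation at most $Re^{-\vartheta i}|v|_j$ on the atoms of $\mathcal U_{j+i}$ inside $\mathcal U_j(u)$.

The **tube** of $a$ is the set $\{b:\sup_U|\gamma(b,\cdot)-\gamma(a,\cdot)|\le r^{1-2\eta}\}$. Put $\delta=r^{1-5\eta}$. The pair $(a,u)$ is **thin** if
$$\alpha(\text{tube of }a)\le r^\kappa\,\alpha\{b:|\gamma(b,u)-\gamma(a,u)|\le\delta\}.$$

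**Lemma 4.2.** *Let $\eta$ be small in terms of $D,L,R,\kappa,\vartheta$, and let $k$ be large. Let $G:U\times\mathbb R\to[0,1]$ be measurable, $r^{-1-\eta}$-Lipschitz in the second variable, and zero unless $u$ is regular. Then*
$$\sup_{|t|\le r^{1-\eta}}\Big|\int\big[G(u,\gamma(a,u)+t)-G(u,\gamma(a,u))\big]dm\Big|\le E(a)+2\int_{\{u:(a,u)\text{ not thin}\}}\sup G(u,\cdot)\,dm,$$
*where $\int E\,d\alpha\le r^{\eta/2}$.*

*Proof.* **Step 1: reduction to one frequency band.** We may assume that some point is regular. By (R1), $A$ is covered by $O(r^{-D})$ sets, each contained in the tube of any of its members. So the elements whose tube has measure less than $r^{D+1}$ form a set of measure $O(r)$. Put $E=1$ there. Divide the other elements into $O(k)$ classes $A_s$, where the tube has measure in $[s,2s)$. Fix one class.

Let $\Theta(u)$ be the set of $t$ such that $\alpha\{b:|\gamma(b,u)-t|\le\delta\}\ge sr^{-\kappa}$. It is covered by $O(r^\kappa/s)$ intervals of length $\delta$. Multiply $G(u,\cdot)$ by a $\delta^{-1}$-Lipschitz cutoff, equal to $1$ within distance $\delta$ of $\Theta(u)$ and to $0$ beyond distance $2\delta$. This does not affect thin pairs, and it accounts for the last term of the lemma. We keep the name $G$ for the product.

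Take a smooth bump function $\phi$, supported in $[-1,1]$ and equal to $1$ near $0$. Put
$$F_{a,u}(t)=\phi(t/\delta)\,G(u,\gamma(a,u)+t),\qquad F_a=\int F_{a,u}\,dm(u).$$
We must bound $F_a(t)-F_a(0)$, and we use a smooth dyadic decomposition in frequency. Frequencies below $r^{-1+2\eta}$ contribute $O(r^\eta)$, because $|t|\le r^{1-\eta}$. Frequencies above $r^{-1-2\eta}$ contribute $O(r^\eta)$, by the Lipschitz bound. There remain $O(k)$ bands $\{1\le\rho|w|\le4\}$, with $cr^{1+2\eta}\le\rho\le r^{1-2\eta}$.

Fix a band, and let $X_a(u)$ be the orthogonal projection of $F_{a,u}$ onto it. Use the norm $\|\cdot\|=\delta^{-1/2}\|\cdot\|_{L^2(\mathbb R)}$, so that $\|X_a(u)\|\le2$. The band contributes at most $C(\delta/\rho)^{1/2}\|\int X_a\,dm\|$. Since $cr^{7\eta}\le\rho/\delta\le r^{3\eta}$, it is enough to prove
$$\int_{A_s}\Big\|\int X_a\,dm\Big\|^2d\alpha\le Ck^3(\rho/\delta)^2+r^{10\eta}.\tag{4.2}$$

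**Step 2: records.** Let $X_{a,j}=\mathbb E[X_a\mid\mathcal U_j]$, and let $\zeta>0$ be small. Put $H_{J+1}=\|X_a\|^2$, and proceed downwards. Call the level $j$ a *record* for $a$, on an atom of $\mathcal U_j$, if
$$\|X_{a,j}\|^2\ge\max\big(e^{-\zeta}\mathbb E[H_{j+1}\mid\mathcal U_j],\,(k\rho/\delta)^2\big).$$
In that case put $H_j=\|X_{a,j}\|^2$. Otherwise let $H_j$ be the sum of the two quantities in the maximum.

In both cases $H_j\ge\|X_{a,j}\|^2$ and $H_j\ge e^{-\zeta}\mathbb E[H_{j+1}\mid\mathcal U_j]$. So at a record,
$$\mathbb E[\|X_{a,j+i}\|^2\mid\mathcal U_j]\le e^{\zeta i}\|X_{a,j}\|^2\qquad(i\ge0).\tag{4.3}$$
At a record we also have $H_j\le\mathbb E[H_{j+1}\mid\mathcal U_j]$, by Jensen's inequality. Let $N(a,u)$ count the levels $j\le J$ that are not records on $\mathcal U_j(u)$. Downward induction gives
$$\Big\|\int X_a\,dm\Big\|^2\le H_0\le4\int_{X_a(u)\ne0}e^{-\zeta N(a,u)}dm+Ck^3(\rho/\delta)^2.\tag{4.4}$$

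**Step 3: two records are not at a critical distance.** Fix a regular $u$, and put $s_0=e^{-R}/10$. Suppose that $|\gamma(a,u)-\gamma(b,u)|\le\rho/10$, and that a level $j<J$ outside $S_0$ is a record for both $a$ and $b$ on $P=\mathcal U_j(u)$. We claim that $v=v_b-v_a$ satisfies
$$|v|_j\notin[s_0\rho,\rho/10].\tag{4.5}$$

Suppose not. Let $\mathsf S_t$ be translation by $t$. For $Y$ in our band, $\|\mathsf S_tY-Y\|\le4|t|\|Y\|/\rho$. If $|t|\le\rho/2$, then also $\|\mathsf S_tY-Y\|\ge|t|\|Y\|/(2\rho)$. On $P$ we have $|v|\le\rho$, and so
$$X_b=\mathsf S_vX_a+O(\rho/\delta).$$

Put $X=X_{a,j}$ and $X'=X_{b,j}$. By symmetry assume $\|X'\|\le\|X\|$. With $v_i=\mathbb E[v\mid\mathcal U_{j+i}]$, we have for every $q$
$$X_{b,j+q}=\mathsf S_{v_q}X_{a,j+q}+\sum_{i>q}\mathbb E\big[(\mathsf S_{v_i}-\mathsf S_{v_{i-1}})X_{a,j+i}\mid\mathcal U_{j+q}\big]+O(\rho/\delta).$$
By (R2), $|v-v_i|\le Re^{-\vartheta i}\rho$. So for $\zeta<\vartheta$, (4.3) shows that the sum has mean norm at most $C_Re^{-\vartheta q/2}\|X\|$ on $P$.

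Orthogonality of martingale increments and (4.3) give $\mathbb E_P\|X_{a,j+q}-X\|^2\le(e^{\zeta q}-1)\|X\|^2$, and likewise for $b$. Also $\rho/\delta\le\|X\|/k$. Hence
$$\mathbb E_P\|\mathsf S_vX-X'\|\le\big(2\sqrt{e^{\zeta q}-1}+C_Re^{-\vartheta q/2}+C/k\big)\|X\|.$$

On the other hand, take independent points $u_1,u_2$ of $P$. The variance bound gives
$$2\,\mathbb E_P\|\mathsf S_vX-X'\|\ge\mathbb E\|\mathsf S_{v(u_1)}X-\mathsf S_{v(u_2)}X\|\ge\frac{\mathbb E|v(u_1)-v(u_2)|}{2\rho}\|X\|\ge\frac{s_0}{R^2}\|X\|.$$
This is a contradiction if $q$ is large and then $\zeta$ is small, in terms of $R$ and $\vartheta$ only.

**Step 4: counting.** Keep $u$ fixed, and let $\beta_1>0$ be small. Consider the elements $a\in A_s$ for which $\gamma(a,u)$ lies in a given interval of length $\rho/10$, and whose non-record levels form a given set $S$ with $\#S\le\beta_1k$. Let $n_j$ be the least number of sets of diameter less than $s_0\rho$, for the distance $|v_a-v_b|_j$, needed to cover them.

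By (R1), $n_J\le1$. If $j\notin S\cup S_0$, a set of diameter less than $s_0\rho$ at level $j+1$ has diameter less than $\rho/10$ at level $j$. By (4.5), its diameter is then less than $s_0\rho$, so $n_j\le n_{j+1}$. At the other levels, a volume estimate in $V$ gives $n_j\le(5e^{p_j})^Dn_{j+1}$. Therefore
$$\log n_0\le\kappa k/10+2D(1+R)\beta_1k.$$
Choose $\beta_1$ so that $n_0\le e^{\kappa k/5}$, and so that there are at most $e^{\kappa k/10}$ possible sets $S$.

Each covering set at level $0$ lies in the tube of any of its members, so it has measure at most $2s$. If $X_a(u)\ne0$, then $\gamma(a,u)$ is within $3\delta$ of $\Theta(u)$. So only $O((\delta/\rho)r^\kappa/s)$ intervals are relevant. For small $\eta$ we obtain
$$\alpha\{a\in A_s:X_a(u)\ne0,\ N(a,u)\le\beta_1k\}\le C\frac\delta\rho\cdot\frac{r^\kappa}{s}\cdot e^{3\kappa k/10}\cdot s\le r^{\kappa/2}.$$
Integrating (4.4) now gives (4.2), provided $11\eta\le\min(\zeta\beta_1,\kappa/2)$. ∎

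### 4.2. The boxes

Cover $\Lambda$ by finitely many boxes of the unstable lamination, with a subordinate Lipschitz partition of unity. We describe one box, and write $\chi$ for its function. In the box, $\mu=\int m_a\,d\alpha(a)$, where $m_a$ is the conditional probability on the plaque $a$. The plaque containing $y$ is $a(y)$. Fix neighborhoods $\operatorname{supp}\chi\Subset Y\Subset Y'$ in the interior of the box. We may assume that the atoms of $\xi^u$ and $\xi^s$ are small compared with these margins.

The constants will be chosen in the order $c_0,\sigma,D,\kappa,R,\eta,\beta$. Put
$$\ell=\lfloor c_0k\rfloor,\qquad i_0=\lceil\bar\lambda\ell/(\lambda\theta^2)\rceil,$$
where $c_0$ is so small that $e^{-5\bar\lambda(K+1)i_0}\ge r^{1/4}$. Here $K$ comes from Lemma 3.4.

Label the plaques by their points on a smooth transversal, and divide the transversal into **cubes** of side $e^{-\bar\lambda\ell/\theta}$. Averaging over translations of the grid, we can arrange that the atom $\xi^s_{i_0}(y)$ lies over a single cube for all $y\in Y$ outside a set of measure $O(r^c)$.

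Fix a cube. The images of its plaques under $f^{-\ell}$ lie in a ball of radius $O(e^{-\lambda\ell})$, and their leaves pass within $\varepsilon=Ce^{-3\bar\lambda\ell}$ of each other's points. Use one exponential chart, centered at one of these points, with center vector $e$. For $x$ on a plaque of the cube, and $b$ in the cube, define the number $\gamma(b,x)$ by requiring that
$$W^s_{loc}(f^{-\ell}x)+\gamma(b,x)\,e\quad\text{meets}\quad W^u_{loc}(f^{-\ell}b).$$
It depends on $x$ only through the stable leaf. It agrees with $\Gamma_{f^{-\ell}x}(W^u_{loc}(f^{-\ell}b))$ up to a factor $1+O(e^{-\lambda\theta\ell})$.

Lemma 3.1, applied after $f^{-\ell}$, gives shadows $h_bx\in b$. Choose $\sigma\in(0,1/10)$ such that $e^{-\lambda\theta\ell}$ and $\varepsilon^{\theta/3}$ are $O(r^{6\sigma})$. By Lemma 3.2,
$$\gamma(b',h_bx)=\gamma(b',x)-\gamma(b,x)+O\big(r^{6\sigma}(|\gamma(b,x)|+|\gamma(b',x)|)+r^9\big).\tag{4.6}$$

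Take a Lipschitz function $\omega_1$ with values in $[0,1]$, equal to $1$ on $Y'$ and vanishing near the boundary of the box. Put
$$\omega(x)=\Big(\omega_1(x)\min\{1,(6-\nu(f^{-\ell}x))^+\}\Big)^{\lceil2/\sigma\rceil}.$$
The expression in parentheses changes by $O(r^{6\sigma})$ under $h_b$. Separating the cases where it is above or below $r^{2\sigma}$, we get $|\omega(h_bx)-\omega(x)|\le r^{2\sigma}\omega(x)+r^3$. Define
$$d_a(b,b')=\sup_{x\in a}\omega(x)|\gamma(b,x)-\gamma(b',x)|,\qquad d(a,b)=d_a(a,b).$$

Apply (4.6) once with $x\in a$ and once with $x\in b$. This shows that *each of $d(b,b')$ and $d_a(b,b')$ is at most twice the other, up to an error*
$$O\big(r^{2\sigma}(d(a,b)+d(a,b'))+r^3\big).\tag{4.7}$$
In particular $d(b,b')\le3d(a,b)+3d(a,b')+O(r^3)$. Put $\Delta=r^{1-\sigma}$. For plaques within $O(\Delta)$ of $a$, the error (4.7) is $O(r^{1+\sigma})$.

Replacing either leaf in the definition of $\gamma$ by its Taylor polynomial of a large fixed order $N$ changes $\gamma$ by at most $r^3$. Up to this error, $x\mapsto\gamma(b,x)$ is a smooth function of the stable $N$-jet at $f^{-\ell}x$. Likewise, $y\mapsto\gamma(a(y),x)$ is a smooth function of the unstable $N$-jet at $f^{-\ell}y$. The derivatives of these functions are uniformly bounded.

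Apply Lemma 3.3 at $f^{-\ell}y$, in both cases, with $e^{-K'\ell/2}\le r^4$. We obtain spaces $V^u(y)$ and $V^s(y)$, of dimension at most $D$, such that eventually:

**(V1)** each $\gamma(b,\cdot)$ is within $r^2$ of $V^u(y)$ on the part of $a(y)$ lying in $\xi^u_{-t}(y)$, for $t\le\ell/2$;

**(V2)** each $\gamma(a(\cdot),x)$ is within $r^2$ of $V^s(y)$ on $\xi^s_{i_0}(y)$.

### 4.3. Comparing the measures of tubes

For plaques in one cube, and $y\in a$, put
$$\mathsf T(a)=\alpha\{b:d(a,b)\le r^{1-3\eta}\},\qquad \mathsf Q(y)=\alpha\{b:d(a,b)\le10\Delta,\ |\gamma(b,y)|\le r^{1-4\eta}\}.$$
The next lemma is the only place where we use that $\mu$ is not flat.

**Lemma 4.3.** *There is $\kappa>0$ such that, for all $\eta<\sigma/10$ and all small $\beta$, the following holds eventually. If $y\in Y$, then $\mathsf T(a(y))\le r^\kappa\mathsf Q(y')$ for all $y'\in\xi^u_T(y)$.*

*Proof.* The diameter of a stable atom will mean the essential diameter of the set of plaques through its points. We collect finitely many conditions that hold eventually, and let $\mathcal G$ be the set of $y\in Y$ satisfying them. The first conditions are (V1), (V2), $\nu(f^{-\ell}y)\le2$, and that $\xi^s_{i_0}(y)$ lies over one cube.

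**Step 1: the atom $\xi^s_{i_0}(y)$ has $d$-diameter larger than $\Delta$.** Eventually $f^{-i}y\in\Omega$ for some $i\in[i_0,2i_0]$. Apply Lemma 3.4 there with radius $e^{-4\bar\lambda i_0}$, and transport the gap forward by (3.2). For a set of $y_1\in\xi^s_i(y)$ of positive measure, the function $|\gamma(a(y_1),\cdot)|$ is at least $r^{1/4}$ at some point of $B^u(y,e^{-2\bar\lambda i_0})$. This function vanishes at $y$.

We need such a point where $\omega=1$. Let $\mathcal N_C$ be the set where $|\log\|Df^n|_{E^c}\||\le C+\beta n/(4L)$ for all $n\ge0$. Its measure tends to $1$ as $C\to\infty$. For suitable $R'$ and $C$, there is therefore a set of positive measure of points $z$ such that:

- the function $R$ of $V^u$ satisfies $R(z)\le R'$;
- $B^u(z,1/R')\subset\xi^u(z)$;
- $\mathcal N_C$ has conditional measure greater than $1-1/(2R'^2)$ in $\xi^u(z)$.

Eventually $f^jy$ belongs to this set for some $0\le j\le\beta k$. The atom $\xi^u_j(y)$ then contains the ball above. By (V1) and the variance bound, $|\gamma(a(y_1),\cdot)|\ge cr^{1/4}$ on a proportion at least $1/(2R'^2)$ of this atom. One of these points belongs to $f^{-j}\mathcal N_C$, and there $\omega=1$. So $d(a(y),a(y_1))\ge cr^{1/4}$, which proves the claim.

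**Step 2: small balls have small stable measure.** Let $i_1(y)$ be the first $i\ge i_0$ for which $\xi^s_i(y)$ has $d$-diameter at most $\Delta$. Then $i_1\le T$, and $i_1>i_0$ on $\mathcal G$. The atoms $Z=\xi^s_{i_1}(y)$ form a measurable partition. Fix such an atom $Z$, its conditional measure $\mu_Z$, and a typical plaque $a$ through it.

By (4.7), the preceding atom has $d_a$-diameter at least $\Delta/7$. Let $p$ be the function of Lemma 3.3 for $V^s$, and put $\sigma'=\sigma/(4\int p\,d\mu+4)$. By (V2), Lemma 3.3(2) and the ergodic theorem, we may require on $\mathcal G$ that
$$\operatorname{diam}_{d_a}\xi^s_i(y)\ge r^{1-\sigma/2}\qquad(i_1\le i\le i_1+\sigma'k).$$
We may also require that $R(f^{-i}y)\le R''$ for at least half of these levels. Here $R$ now refers to $V^s$, and $R''$ is a fixed constant.

Let $\mathcal B$ be a $d_a$-ball of radius $10r^{1-3\eta}$. Choose $q$ with $R''e^{-\vartheta q}\le1/(4R'')$. At one of the levels just mentioned, choose a function $\omega(x)\gamma(a(\cdot),x)$, with $x\in a$, that realizes at least half of the diameter. Approximate it by $v\in V^s(y)$.

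On the atoms of $\xi^s_{i+q}$ that meet $\mathcal B$ in positive measure, $v$ stays within $|v|_i/(2R'')$ of a constant. By the variance bound, these atoms occupy a proportion at most $1-1/(2R''^2)$ of $\xi^s_i(y)$.

Thus every point of $\mathcal G\cap\mathcal B$ passes through at least $\sigma'k/2$ atoms with this last property. At least a fraction $1/q$ of their levels lie in one residue class modulo $q$. Successive conditioning gives
$$\mu_Z(\mathcal G\cap\mathcal B)\le q\big(1-1/(2R''^2)\big)^{\sigma'k/(2q)}\le r^{2\kappa}.\tag{4.8}$$
This defines $\kappa$, which does not depend on $\eta$ or $\beta$.

**Step 3: conclusion.** Suppose that $y_1,\dots,y_n$ are typical points of $Z\cap\mathcal G$, that $n\ge r^{-\kappa}$, and that their plaques are $10r^{1-3\eta}$-separated for $d_a$. By (4.7), the sets defining the numbers $\mathsf T(a(y_l))$ are disjoint.

The points $y_l$ lie on one stable leaf, and $\omega(y_l)=1$. So every plaque $b$ in any of these sets satisfies $|\gamma(b,y_{l'})|\le r^{1-3\eta}$ and $d(a(y_{l'}),b)\le10\Delta$, for every $l'$. Moreover, $\gamma(b,\cdot)$ oscillates by at most $r^2$ on the atoms of $\xi^u_T$. Hence the point $y_l$ with the smallest value of $\mathsf T$ satisfies the conclusion of the lemma.

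It follows that the points of $Z\cap\mathcal G$ where the conclusion fails are covered by at most $r^{-\kappa}$ balls $\mathcal B$. By (4.8), they have $\mu_Z$-measure at most $r^\kappa$. Integrate over $Z$ and apply the Borel–Cantelli lemma. ∎

### 4.4. Proof of the Main Inequality

On a plaque $a$, use the partitions $\mathcal U_0=\{a\}$ and $\mathcal U_j=\xi^u_{j-1}|_a$ for $1\le j\le T+1$. Use the functions $\gamma(b,\cdot)$, with $b$ in the cube of $a$. After discarding a null set, essential and actual oscillations agree.

Eventually every $y\in Y$ is regular on its plaque. Indeed, by (3.1), eventually $a(y)\subset\xi^u_{-t}(y)$ for some $t\le\beta k$. Take $V=V^u(y)$. Then (R1) follows from (V1) and the choice of $L$.

For (R2), choose the constant $R$ so large that $1+p$ has integral at most $\kappa/(50DL)$ over the set where $p>R$ or $R(\cdot)>R$. Let $S_0$ consist of the visits to this set and of the level $0$. The latter has $p_0\le C\beta k$. Now (R2) follows from Lemma 3.3 and the ergodic theorem.

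Fix $\eta<\min(\sigma,\theta)/10$ as in Lemma 4.2, and then $\beta$ much smaller than $\eta$. Call $x$ *good* if the following hold:

- $|\log\|Df^i|_{E^c_x}\||\le\beta k$ for $0\le i\le4T$;
- for each box with $f^Tx\in Y$, the point $f^Tx$ is regular and satisfies Lemma 4.3.

Let $\mathcal E_k$ be the union of the atoms of $\xi^u_{5T}$ in which the good points have measure zero. Eventually $x\notin\mathcal E_k$. Outside $\mathcal E_k$, the first condition holds with $2\beta$ in place of $\beta$.

Put $\mathcal E'=f^T\mathcal E_k$. Every $y\in\operatorname{supp}\chi\setminus\mathcal E'$ is regular, has $\omega(y)=1$, and satisfies $\mathsf T(a(y))\le r^\kappa\mathsf Q(y)$. Write $\mathsf b(a)=\int_{\mathcal E'}\chi\,dm_a$.

**Step 1: reduction to plaques.** Put $w(y)=Df^{T+\ell}e(f^{-\ell}y)$, and
$$I(a)=\sup_{|t|\le r^{1-\eta}}\Big|\int\chi(y)\big[\varphi(f^Ty+tw(y))-\varphi(f^Ty)\big]dm_a(y)\Big|.$$
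Use the partition of unity to decompose $f^TB^u(x,\tau)$ into plaques. The incomplete plaques carry mass $O(r)$. On the others, the image of the volume is proportional to $m_a$, up to a factor $1+O(r^c)$.

For $y\in a$, the center derivative of $f^{T-\ell}$ at $f^{-T}y$ is constant up to a factor $1+O(r^{6\sigma})$. It is at most $Ce^{2\beta k}$ if $a\not\subset\mathcal E'$. So each plaque contributes at most $I(a)+2\mathsf b(a)+O(r^c)$.

Let $W'$ be the set of plaques contained in $f^TW$. By (3.1), the plaques that meet $f^TW$ without being contained in it have measure $O(r)$. By (4.1), it now suffices to prove, for each box,
$$\int_{W'}I\,d\alpha\le O(r^c)+C\int_{W'}\mathsf b\,d\alpha.\tag{4.9}$$

**Step 2: grouping the plaques.** Plaques with no regular point satisfy $I\le\mathsf b$, and we discard them. Among the remaining plaques of each cube, choose a maximal family that is $\Delta$-separated for $d(a,b)+d(b,a)$. Assign every remaining plaque to a member of the family within distance $\Delta$. This divides $W'$ into groups.

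By (4.7) and (R1), near any of these plaques $d$ is comparable, at scale $\Delta$, to a seminorm on a space of dimension at most $D$. So for each $C$, the balls of radius $C\Delta$ around the members of the family have bounded overlap.

In each group, choose a typical plaque $a_0$ for which $\mathsf b(a_0)$ is at most the average of $\mathsf b$ over the group. Let $A=\{b:d(a_0,b)\le C\Delta\}$, with $C$ large. Then $\sum\alpha(A)=O(1)$.

**Step 3: smoothing in each group.** Take $U=a_0$, and normalize $\alpha$ on $A$. Put
$$G(x,t)=\chi(x)\,\mathbf 1_{x\notin\mathcal E'}\;\varphi(f^Tx+tw(x))$$
for $|t|\le r^{1/2}$, extended by constants beyond this interval. This function is $r^{-1-\eta}$-Lipschitz in $t$.

Let $a$ belong to the group, let $x\in a_0\cap\operatorname{supp}\chi\setminus\mathcal E'$, and put $y=h_ax$. Lemma 3.1 gives, for $|t|\le r^{1-\eta}$,
$$f^Ty+tw(y)=f^Tx+(\gamma(a,x)+t)w(x)+O(r^{1+\sigma/2}).$$
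The map $h_a$ is injective, and it preserves the measures and $\chi$ up to $O(r^c)$. So the part of $a$ outside its image has $\chi\,m_a$-mass at most $\mathsf b(a_0)+O(r^c)$. Consequently $I(a)$ is at most the left side of Lemma 4.2, plus $O(\mathsf b(a_0)+r^c)$.

By (4.7), the tube of $a$ is contained in the set defining $\mathsf T(a)$. By (4.6), the set defining $\mathsf Q(y)$ is contained in $\{b\in A:|\gamma(b,x)-\gamma(a,x)|\le\delta\}$. Hence $(a,x)$ is thin whenever $y\in\operatorname{supp}\chi\setminus\mathcal E'$. The last term in Lemma 4.2 is therefore $O(\mathsf b(a)+r^c)$.

Integrate over the group, using the choice of $a_0$, and sum over the groups. The terms $E$ contribute at most $r^{\eta/2}\sum\alpha(A)$. This proves (4.9), and Proposition 4.1. ∎

## 5. Physical Measures

Extend $E^u$ to a Hölder plane field near $\Lambda$. We call an ergodic u-Gibbs state $\mu$ **absorbing** if there are an open set $\mathcal O$ meeting its support, and $\tau_0,c>0$, with the following property. Every $C^1$ disc of dimension $\dim E^u$ and radius $\tau_0$, centered in $\mathcal O$ and making an angle less than $c$ with $E^u$, has a proportion at least $c$ of its volume in $B(\mu)$. By Fubini's theorem, an absorbing state is physical.

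### 5.1. Existence of physical measures

**Proposition 5.1.** *An ergodic u-Gibbs state with zero center exponent that is not flat is absorbing.*

*Proof.* Define $k_{j+1}=\lceil(1+\eta/2)k_j\rceil$, starting from a large integer. Let $r_j,T_j,\tau_j$ be the corresponding quantities, and put $n_j=\sum_{i<j}2T_i=O(k_j)$.

Let $\|\cdot\|_*$ be the norm dual to the Lipschitz norm, and put
$$\operatorname{err}_j(z)=T_j^{-1}\max_{i\le2T_j}\Big\|\sum_{l<i}(\delta_{f^lz}-\mu)\Big\|_*.$$
By the ergodic theorem, there is a sequence $\epsilon_j\to0$, with $\epsilon_j\ge1/k_j$, such that almost surely $\operatorname{err}_j(f^{n_j}x)\le\epsilon_j$ for large $j$.

Let $\mathcal F_j$ be the union of $\mathcal E_{k_j}$ and of the atoms of $\xi^u_{5T_j}$ on which $\operatorname{err}_j>\epsilon_j$ almost everywhere. Then
$$\mu\Big(\bigcup_{j\ge j_0}f^{-n_j}\mathcal F_j\Big)\longrightarrow0\qquad\text{as }j_0\to\infty.\tag{5.1}$$

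A *$j$-disc* is a $C^1$ disc of dimension $\dim E^u$ and radius $\tau_j$, making an angle at most $r_j^\theta$ with $E^u$. Write $m_\Sigma$ for the normalized volume on a disc $\Sigma$. Fix a large $j_1$, and define downwards
$$X_{j_1}=M,\qquad X_j=\{\operatorname{err}_j\le3\epsilon_j\}\cap f^{-2T_j}X_{j+1}.$$
Let $F_j(x)$ be the infimum of $m_\Sigma(X_j)$ over the $j$-discs centered at distance less than $r_j$ from $x$. This function is upper semicontinuous, and $F_{j_1}=1$.

We compare $F_j$ with $F_{j+1}$, dropping the index $j$ from $k,r,T,\tau$. Put
$$\varphi(z)=\min\Big\{1,\ \inf_{\Sigma'}\big[m_{\Sigma'}(X_{j+1})+\operatorname{dist}(z,\text{center of }\Sigma')/r_{j+1}\big]\Big\},$$
where $\Sigma'$ ranges over the $(j+1)$-discs. This function is $r_{j+1}^{-1}$-Lipschitz, and $\varphi\ge F_{j+1}$.

Let $\Sigma$ be a $j$-disc centered within $r$ of $x\in\Lambda$. Extend it to a larger graph of comparable slope, and apply Lemma 3.1 to $B^u(x,\tau)$ with $\varepsilon=Cr$. Outside a boundary layer of relative volume $O(r^c)$, the shadows of the points $y\notin\mathcal F_j$ lie well inside $\Sigma$.

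The two discs are parallel up to $O(\tau r^\theta)=O(r^{1+\theta/2})$. So there is a number $t$, with $|t|\le Cr$, such that $\Gamma_y(\Sigma)=te(y)+O(r^{1+\theta/2})$ for all these $y$. Hence
$$f^{2T}hy=f^{2T}y+t\,Df^{2T}e(y)+O(r^{1+\theta/3}).$$

By Lemma 3.1(2), $f^{2T}\Sigma$ contains a $(j+1)$-disc centered at this point. Its preimage shadows the orbit of $y$, so it lies in $\{\operatorname{err}_j\le3\epsilon_j\}$. The density of $f^{2T}_*m_\Sigma$ on this disc is constant up to a factor $1+O(r^c)$. Averaging over these discs and applying Fubini's theorem gives
$$m_\Sigma(X_j)\ge\operatorname{Av}_x\big[\varphi(f^{2T}y+t\,Df^{2T}e(y))\big]-\operatorname{Av}_x\mathbf 1_{\mathcal F_j}-O(r^c).$$
Take the infimum over $\Sigma$, and apply Proposition 4.1 and (4.1). For every union $W$ of atoms of $\xi^u$, we get
$$\int_WF_j\,d\mu\ge\int_WF_{j+1}\circ f^{2T_j}\,d\mu-C\mu(W\cap\mathcal F_j)-O(r_j^c).\tag{5.2}$$

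Let $W_j$ be the complement of $\bigcup_{j_0\le i\le j-3}f^{-n_i}\mathcal F_i$. These sets decrease. Since $n_i+5T_i\le n_{i+3}$, the set $f^{n_j}W_j$ is a union of atoms of $\xi^u$. Each point belongs to at most three of the sets $W_j\cap f^{-n_j}\mathcal F_j$. Summing (5.2) gives
$$\int F_{j_0}\,d\mu\ge1-C\mu\Big(\bigcup_{j\ge j_0}f^{-n_j}\mathcal F_j\Big)-C\sum_{j\ge j_0}r_j^c.$$
By (5.1), this is at least $3/4$ for a large $j_0$ that does not depend on $j_1$.

As $j_1\to\infty$, the functions $F_{j_0}$ decrease, and the sets $X_{j_0}$ decrease to a subset of $B(\mu)$. So there is $x\in\operatorname{supp}\mu$ with $F_{j_0}(x)\ge1/2$ for every $j_1$. Every $j_0$-disc centered within $r_{j_0}$ of $x$ then has at least half of its volume in $B(\mu)$. ∎

Ergodic u-Gibbs states with negative center exponent are also absorbing, by the argument of [BV]. Indeed, a typical unstable disc contains a set of positive volume of generic points whose Pesin stable manifolds have uniform size and dimension $\dim E^s+1$. Absolute continuity transfers this set to all nearby discs.

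### 5.2. Proof of Theorem B

We prove the assertions of Theorem B for every absorbing state $\mu$. Let $\Sigma$ be a $C^2$ disc near $\Lambda$, tangent to an unstable cone field. Its iterates have bounded distortion, and their angle with $E^u$ tends to zero. Let $E$ be the set of interior points of $\Sigma$, outside $B(\mu)$, that visit $\mathcal O$ infinitely often. We claim that $m_\Sigma(E)=0$.

Take a relatively open set $E'\supset E$. For each $z\in E$, choose a large $n$ such that $f^nz\in\mathcal O$, and such that the preimage $P_n(z)$ of the $\tau_0$-disc of $f^n\Sigma$ around $f^nz$ lies in $E'$. Select a maximal disjoint family of these sets, in order of increasing $n$.

If $P_{n'}(z')$ meets $P_n(z)$ and $n'\ge n$, then backward contraction places $P_{n'}(z')$ in the analogue of $P_n(z)$ with radius $4\tau_0$. By bounded distortion, the selected sets have total volume at least $c\,m_\Sigma(E)$. Each has a definite proportion of its volume in $B(\mu)$. So $m_\Sigma(E'\setminus E)\ge c\,m_\Sigma(E)$, with $c$ independent of $E'$. The claim follows.

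Foliating a neighborhood of $\Lambda$ locally by such discs gives the statement about Lebesgue almost every point. If an ergodic u-Gibbs state $\mu'$ has $\mu'(\mathcal O)>0$, apply the claim to a $\mu'$-typical unstable disc. Almost all its points lie in both $B(\mu')$ and $B(\mu)$, so $\mu'=\mu$. ∎

### 5.3. Proof of Theorem A

By hypothesis and §5.1, every ergodic u-Gibbs state with $\lambda^c\le0$ is absorbing.

*Finiteness.* Suppose that infinitely many distinct such states $\mu_n$ converge to $\mu_\infty$. Then $\lambda^c(\mu_\infty)\le0$, so the ergodic components of $\mu_\infty$ with $\lambda^c\le0$ have positive weight. One of them, $\mu$, has its support contained in that of $\mu_\infty$. Its open set $\mathcal O$ satisfies $\mu_\infty(\mathcal O)>0$. So $\mu_n(\mathcal O)>0$ for large $n$, and §5.2 gives $\mu_n=\mu$, a contradiction. Let $\mu_1,\dots,\mu_l$ be these states, and let $\mathcal O_*$ be the union of their open sets.

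*The basins.* The u-Gibbs states that give $\mathcal O_*$ measure zero form a compact set. Their ergodic components all have positive center exponent. So $\lambda^c\ge c>0$ on this set.

Almost every point that visits $\mathcal O_*$ infinitely often lies in some $B(\mu_i)$. For almost every other point $z\in B(\Lambda)$, the limits of the empirical measures belong to the compact set above. Thus $\lambda^c(z)\ge c$, and Proposition 2.1(3) covers these points by finitely many more basins. The resulting basins have full measure in $B(\Lambda)$, so there is no other physical measure on $\Lambda$. ∎

### 5.4. Proof of Corollary C

Absorbing states are physical, so there are at most countably many. Almost every point that visits one of their open sets infinitely often lies in the corresponding basin.

For almost every other point $z$, the ergodic components of its limit measures are not absorbing. Each of them has positive center exponent, or has zero center exponent and is flat. If $\lambda^c(z)>0$, apply Proposition 2.1(3). Otherwise, every limit measure has only components of the second kind. ∎

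## 6. Attractors with Finite Contact

**Proposition 6.1.** *Suppose that $W^u(x)$ and $W^u(y)$ never have contact of infinite order when $x\ne y$ are points of $\Lambda$ on one local stable leaf. Then the conclusion of Theorem A holds.*

*Proof.* Let $\mu$ be a flat ergodic u-Gibbs state with $\lambda^c(\mu)=0$. By hypothesis, its conditional measures on stable leaves are Dirac masses. These leaves are its full Pesin stable manifolds, so $\mu$ has zero entropy [LY]. But a u-Gibbs state has positive entropy, which is a contradiction. ∎

The transversality condition (H1) of [Bo] implies the hypothesis of Proposition 6.1. So for $C^\infty$ maps, the neutrality condition (H2) and the Lipschitz condition (H3′) of [Bo] are not needed for finiteness and covering.

**Remark 6.2.** The second alternative in the theorem of the introduction cannot be omitted. The product of an Anosov diffeomorphism with the identity of the circle has no physical measure. The two alternatives are not exclusive, as the product of a linear Anosov map with an irrational rotation shows.

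**Remark 6.3.** If $f$ and the stable foliation are real analytic, then the gap between two unstable leaves is measured by an analytic function. In this case flatness is true joint integrability at almost every pair of points. We do not know whether the same holds for every $C^\infty$ attractor.
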